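\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp spectral multipliers on the disc]
{Sharp spectral multipliers for the Dirichlet Laplacian on the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weighted Plancherel estimates and a sharp $L^p$ spectral multiplier theorem for the Dirichlet Laplacian on the unit disc. As a consequence we find, for every $p$, the critical exponent for Bochner-Riesz summability of two-dimensional Fourier-Bessel series. It coincides with the exponent in the Carleson-Sj\"olin theorem.
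\end{abstract}

\maketitle

\section{Introduction}

Let $\D\subset\R^2$ be the unit disc, with Lebesgue measure and polar coordinates $(r,\phi)$. We study the operator
\begin{equation}\label{eqL}
L=-\partial_r^2-r^{-1}\partial_r-r^{-2}\partial_\phi^2
\end{equation}
on $L^2(\D)$ with the Dirichlet boundary condition. Sharp $L^p$ multiplier and summability theorems for $L$ are known for $p\ge 8$ and $p\le 8/7$, by the work of C.D.~Sogge \cite{So3} and of H.F.~Smith and C.D.~Sogge \cite{SmS}. Our goal is to prove them for all $p$.

The strategy comes from the paper \cite{ChS} of P.~Chen and A.~Sikora on Grushin type operators such as $-\partial_x^2-|x|\partial_y^2$, which builds on \cite{Heb,MaS}. They separate variables, prove a Plancherel estimate by summing eigenfunctions across their turning points, and apply H\"older's inequality only on the small region to which these eigenfunctions are confined. This is relevant to \eqref{eqL} because $L+\partial_\phi^2$ is an operator of the same kind: its coefficient $r^{-2}-1$ vanishes to first order on the boundary. Their argument adapts directly to the waves which stay closest to the boundary (Proposition~\ref{glance}). The other waves require a phase space version of it (Proposition~\ref{planch}) and a bilinear estimate which uses the quantization of the spectrum (Lemma~\ref{bilin}).

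The operator $L$ is positive and self-adjoint. Its eigenfunctions are $J_\nu(j_{\nu,k}r)e^{i\nu\phi}$, where $\nu\in\Z$ and $j_{\nu,k}$ is the $k$-th positive zero of the Bessel function $J_\nu$. If $e_{\nu,k}$ are their normalizations, then each bounded function $F\colon\R_+\to\C$ defines a bounded operator
$$
F(L)f=\sum_{\nu,k}F(j_{\nu,k}^2)\langle f,e_{\nu,k}\rangle e_{\nu,k}
$$
on $L^2(\D)$. We ask how smooth $F$ must be for $F(L)$ to be bounded on $L^p(\D)$, and for which $\kappa$ the Bochner-Riesz means $(1-tL)_+^\kappa$ are uniformly bounded on $L^p(\D)$.

In the plane these questions were answered by Carleson and Sj\"olin \cite{CaS} and by Carbery, Gasper and Trebels \cite{Ca,CGT}. The summability result also holds on the two-sphere \cite{So1}. On a general closed surface it holds for $p\ge6$, as a consequence of spectral cluster estimates \cite{So2}. On surfaces with boundary the required cluster estimates hold for $p\ge 8$ \cite{SmS}; see \cite{COSY,DOS} for the passage from such estimates to multipliers. Grieser \cite{Gr} observed that on the disc they fail for every $p<8$, because of the whispering gallery modes. So this method cannot go further, and on $L^4(\D)$ it gives only $\kappa>1/6$. The other sharp results for the disc that we know concern radial functions or mixed radial-angular norms \cite{BC,CR}.

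\bigskip

Our main results show that the boundary causes no loss at all. Fix a non-zero function $\eta\in C_c^\infty(\R_+)$, let $W_2^s$ be the $L^2$ Sobolev space of order $s$ on $\R$, and put
$$
s(p)=\max\Big\{2\Big|\frac1p-\frac12\Big|,\ \frac12\Big\}.
$$

\begin{theorem}\label{thm1}
Let $1<p<\infty$ and $s>s(p)$. Then every continuous function $F\colon\R_+\to\C$ satisfies
$$
\|F(L)\|_{L^p(\D)\to L^p(\D)}\le C_{p,s}\sup_{t>0}\|\eta\,F(t\,\cdot)\|_{W_2^s}.
$$
\end{theorem}

For $p\neq2$ the threshold $s(p)$ cannot be lowered, as we show in Section~\ref{sec5}. For Bochner-Riesz means we obtain a necessary and sufficient condition.

\begin{theorem}\label{thm2}
Let $1\le p\le\infty$, $p\ne2$ and $\kappa\ge0$. The operators $(1-tL)_+^\kappa$, $t>0$, are uniformly bounded on $L^p(\D)$ if and only if $\kappa>s(p)-1/2$. In particular, every $\kappa>0$ suffices when $4/3\le p\le4$.
\end{theorem}

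Both theorems are deduced in Section~\ref{sec4} from one $L^4$ estimate, proved in Section~\ref{sec3}. Since cluster estimates are not sufficient here, that estimate has to follow waves through a number of reflections which can be any power of the frequency.

Besides \cite{ChS} we use the following ideas of other authors. The decomposition by the angle of incidence is that of \cite{SmS}. The expansion into reflected waves is the Bessel form of the Airy-Poisson formula of Ivanovici, Lebeau and Planchon \cite{ILP}. The $L^4$ argument goes back to Fefferman \cite{Fe2}, C\'ordoba \cite{Co} and Carbery \cite{Ca}, and we use it in the bilinear form of \cite{TVV,LRS}. The quantity \eqref{defX} is a variant of the wave envelope sums of Guth, Wang and Zhang \cite{GWZ}.

\section{Notation and preliminaries}\label{sec2}

We write $X\lesssim Y$ if $X\le CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. In estimates of derivatives the constant may depend on their order. We fix an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We begin with the multiplier results which we take from the literature.

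\begin{proposition}\label{known}
Below $F$ is supported in a fixed compact subset of $\R_+$, $G$ is supported in a fixed compact subset of $\R$, and $t>0$ is arbitrary.

{\rm(i)} If $s>1/2$, then $\|F(t\sqrt{-\Delta})\|_{L^4(\R^2)\to L^4(\R^2)}\lesssim\|F\|_{W_2^s}$.

{\rm(ii)} The kernel of $\cos(t\sqrt L)$ is supported in $|x-y|\le t$. Moreover $\|G(tL)\|_{2\to\infty}\lesssim t^{-1/2}\sup|G|$, and $\|G(tL)\|_{p\to p}\lesssim\|G\|_{C^3}$ for $1\le p\le\infty$.

{\rm(iii)} Theorem~\ref{thm1} holds if $s>1$. Bochner-Riesz means of order $\kappa>1/2$ are uniformly bounded on $L^1(\D)$ and $L^\infty(\D)$.

{\rm(iv)} Let $1<p_0<2$ and $s>s(p_0)$. Suppose that $\|F(t\sqrt L)\|_{p_0\to p_0}\lesssim\|F\|_{W_2^s}$ for all $t>0$ and all $F$ supported in $[1/4,4]$. Then Theorem~\ref{thm1} holds with this $s$ for $p_0<p<p_0'$.
\end{proposition}

\begin{proof}
For (i) see \cite{CGT}. Finite propagation speed is classical. The heat kernel of $L$ is dominated by that of the plane, so it satisfies Gaussian bounds on the doubling space $\D$ of dimension two. Hence the rest of (ii) follows from \cite[Section 4]{DOS}, and (iv) follows from \cite[Theorem 3.3]{SYY}. For (iii) see \cite{Xu} and \cite{So3}.
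\end{proof}

Next we describe the eigenfunctions. For $z>0$ and $\nu\in\R$ write
$$
J_\nu(z)+iY_\nu(z)=M(z,\nu)e^{i\omega(z,\nu)}
$$
with smooth $M>0$ and smooth real $\omega$. For $|\nu|<z$ put
$$
\Omega(z,\nu)=\sqrt{z^2-\nu^2}-\nu\arccos(\nu/z).
$$
This function is homogeneous of degree one, and
$$
\partial_z\Omega=z^{-1}\sqrt{z^2-\nu^2},\qquad \partial_\nu\Omega=-\arccos(\nu/z),\qquad \partial_\nu^2\Omega=(z^2-\nu^2)^{-1/2}.
$$
The following facts are classical. We include a proof because we need derivatives with respect to the order.

\begin{proposition}\label{bessel}
Let $\partial^\alpha$ denote derivatives in $(z,\nu)$.

{\rm(i)} There is a constant $C_0$ such that, whenever $d=z-|\nu|\ge C_0z^{1/3}$,
$$
|\partial^\alpha M|\lesssim(zd)^{-1/4}d^{-|\alpha|},\qquad
|\partial^\alpha\nabla(\omega-\Omega)|\lesssim d^{-1-|\alpha|}.
$$

{\rm(ii)} There is a smooth function $\tilde J(z,\nu)$, equal to $J_\nu(z)$ for $\nu\in\Z$, such that for every $C$ and $l$, in the region $\nu\ge z-C(1+z)^{1/3}$,
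$$
|\partial^\alpha\tilde J|\lesssim(1+z)^{-(1+|\alpha|)/3}\big(1+|\nu-z|(1+z)^{-1/3}\big)^{-l}.
$$

{\rm(iii)} For $\nu\in\Z$ every zero $j=j_{\nu,k}$ satisfies $j>|\nu|$ and
$$
\int_0^1J_\nu(jr)^2r\,dr=\frac{\partial_z\omega(j,\nu)}{\pi j}\gtrsim j^{-2}.
$$
If $\nu\ge1$, then $j_{\nu+1,k}-j_{\nu,k}\gtrsim1$, and for $1\le d\le\nu$ the interval $[\nu,\nu+d]$ contains $O(1+d^{3/2}\nu^{-1/2})$ zeros of $J_\nu$.
\end{proposition}

\begin{proof}
Set
$$
W(z,\nu)=\int_0^\infty K_0(2z\sinh t)e^{-2\nu t}dt=\int_0^\infty\!\!\int_0^\infty e^{-2(z\cosh u\sinh t+\nu t)}dt\,du .
$$
The Wronskian relation and the formulae of Nicholson and Watson \cite[\S13.73]{Wa} read
$$
M^2\partial_z\omega=\frac2{\pi z},\quad M^2=\frac4{\pi^2}\big(W(z,\nu)+W(z,-\nu)\big),\quad M^2\partial_\nu\omega=-\frac4\pi W(z,\nu).
$$
To prove (i), let $(z,\nu)$ vary in the complex polydisc of radius $d/10$ about the given point, and put $Z=z\cosh u$. Then $|Z\pm\nu|\sim\operatorname{Re}(Z\pm\nu)\gtrsim d\cosh u$ and $|e^{-2Z(\sinh t-t)}-1|\lesssim|Z|t^3$. So the inner integral in $W(z,\pm\nu)$ equals $(2(Z\pm\nu))^{-1}(1+O(|z|d^{-3}))$, and
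$$
W(z,\pm\nu)=\frac{\arccos(\pm\nu/z)}{2\sqrt{z^2-\nu^2}}\big(1+O(|z|d^{-3})\big).
$$
It follows that $M$ and $\nabla(\omega-\Omega)$ extend holomorphically to the polydisc, where they are $O(|zd|^{-1/4})$ and $O(|z|^{1/2}d^{-5/2})=O(1/d)$ respectively. Cauchy's inequalities give (i).

For (ii) take $\tilde J=(2\pi)^{-1}\int e^{i(z\sin w-\nu w)}\beta(w)dw$, where $\beta$ is smooth, supported in $|w|\le3\pi/2$, and $\sum_n\beta(w+2\pi n)=1$. The estimate is clear for bounded $z$. For large $z$ substitute $w=z^{-1/3}u$. Each derivative in $(z,\nu)$ brings a factor $O(z^{-1/3}|u|)$. The derivative of the phase in $u$ has size $|\nu-z|z^{-1/3}+u^2$ as soon as this quantity is large. Integration by parts gives the claim.

In (iii) the inequality $j>|\nu|$ is standard, and the integral equals $\frac12J_\nu'(j)^2=\frac12M^2(\partial_z\omega)^2$. If $z\ge\max\{1,|\nu|\}$, then $W(z,\nu)\le\iint e^{-u^2t-t^3/3}dt\,du<\infty$. Hence $M\lesssim1$, which gives the lower bound. Since $\omega$ is constant along the curve $\nu\mapsto(j_{\nu,k},\nu)$, we have $dj_{\nu,k}/d\nu=2jW(j,\nu)$. This is $\gtrsim1$, as one sees by restricting the integral to $t\le1/j$. The last assertion follows from Sturm's comparison theorem, because $z^{1/2}J_\nu(z)$ solves $y''+(1-(\nu^2-\frac14)z^{-2})y=0$.
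\end{proof}

For $f=\sum_\nu f_\nu(r)e^{i\nu\phi}\in L^2(\D)$ put $\cH f(\tau,\nu)=\int_0^1J_\nu(\tau r)f_\nu(r)\,r\,dr$. Plancherel's theorem for the Hankel transform states that
\begin{equation}\label{hankel}
2\pi\sum_\nu\int_0^\infty|\cH f(\tau,\nu)|^2\tau\,d\tau=\|f\|_2^2 .
\end{equation}
With a function $m(\tau,\nu)$ we associate two operators on $L^2(\D)$,
\begin{align*}
S_mf&=\sum_{\nu,k}m(j_{\nu,k},\nu)\langle f,e_{\nu,k}\rangle e_{\nu,k},\\
S^0_mf&=\sum_\nu e^{i\nu\phi}\int_0^\infty m(\tau,\nu)J_\nu(\tau r)\cH f(\tau,\nu)\,\tau\,d\tau .
\end{align*}
If $m$ depends only on $\tau$, then $S_m=m(\sqrt L)$ and $S_m^0=1_\D\,m(\sqrt{-\Delta})\,1_\D$. One reflection at the boundary corresponds to the factor
$$
B(\tau,\nu)=-e^{2i\omega(\tau,\nu)}.
$$

\begin{proposition}\label{poisson}
If $m$ is smooth and compactly supported in $\R_+\times\Z$, then $S_m=\sum_{n\in\Z}S^0_{mB^n}$, and the series of kernels converges uniformly.
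\end{proposition}

\begin{proof}
We have $\partial_z\omega>0$, and $J_\nu(\tau)=0$ exactly when $B(\tau,\nu)=1$. Poisson's formula in the variable $\omega$ gives, for $g\in C_c^\infty(\R_+)$,
$$
\sum_n\int g(\tau)B(\tau,\nu)^n\,\tau\,d\tau=\sum_k\frac{\pi j_{\nu,k}}{\partial_z\omega(j_{\nu,k},\nu)}\,g(j_{\nu,k}).
$$
Take $g(\tau)=m(\tau,\nu)J_\nu(\tau r)J_\nu(\tau r')$ and use Proposition~\ref{bessel}(iii).
\end{proof}

\section{Crucial estimates}\label{sec3}

Fix $\zeta\in C_c^\infty(\R_+)$, $A\ge1$ and $0<\varepsilon<1/100$. In this section $\lambda$ is large and
\begin{equation}\label{hypF}
\lambda^{-11/12}\le T\le\lambda^A,\qquad\supp\hat F\subset[-T,T],\qquad\|F\|_2=T^{-1/2}.
\end{equation}
Then $\|F^{(l)}\|_\infty\lesssim T^l$ and $\|F'\|_2\le T\|F\|_2$. Put $\Gamma=\lambda^\varepsilon$. We write $X\lessapprox Y$ if $X\lesssim\Gamma^CY$ with an absolute exponent $C$. Our aim is to show that $\zeta(\sqrt L/\lambda)F(\sqrt L)$ has norm $\lessapprox1$ on $L^4(\D)$.

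A quantity is called \emph{negligible} if it is $O(\lambda^{-l})$ for every $l$. Functions $f$ are always normalized in the relevant norm, and negligible errors are omitted from inequalities. We use two standard facts. First, if $\Phi$ is real, $a$ is compactly supported, $R\ge1$, and on $\supp a$ we have
\begin{equation}\label{ibp}
|a^{(l)}|\lesssim Q^l,\qquad|\Phi'|\gtrsim RQ,\qquad|\Phi^{(l+1)}|\lesssim|\Phi'|Q^l\qquad(l\ge0),
\end{equation}
then $\int ae^{i\Phi}=O(R^{-l}|\supp a|)$ for all $l$. Second, if $m$ is supported in $|\nu|\lesssim\lambda$ and $|m^{(l)}|\lesssim\rho^l$ for all $l$, then
\begin{equation}\label{series}
\check m(w)=\sum_{\nu\in\Z}m(\nu)e^{i\nu w}\quad\text{is negligible for }\dist(w,2\pi\Z)\ge\Gamma\rho,
\end{equation}
together with its derivatives.

The pair $(\tau,\nu)$ describes rays at distance $|\nu|/\tau$ from the origin. If $\tau\sim\lambda$ and $\tau-|\nu|\sim\lambda\theta^2$, they meet the boundary at an angle comparable to $\theta$. The smallest angle that we distinguish is
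$$
\theta_0=\Gamma\max\{(\lambda T)^{-1/2},\lambda^{-1/3}\}.
$$
Proposition~\ref{bessel}(ii) and the identity $J_{-\nu}=(-1)^\nu J_\nu$ give the following confinement property. If $\theta\ge\theta_0$, $\tau\sim\lambda$ and $\tau-|\nu|\lesssim\lambda\theta^2$, then
\begin{equation}\label{confine}
J_\nu(\tau r)\quad\text{is negligible for }0\le r\le1-C\theta^2 .
\end{equation}
We start with the angles below $\theta_0$, following the scheme of \cite{ChS}. Put
$$
\Pi_0(\tau,\nu)=\zeta(\tau/\lambda)\,\chi\big((\tau-|\nu|)/(\lambda\theta_0^2)\big).
$$

\begin{proposition}\label{glance}
Let $S$ be $S_{F\Pi_0}$ or $S^0_{F\Pi_0}$, and let $K$ be its kernel. Then for all $y\in\D$,
\begin{equation}\label{wp0}
\int_\D\big(1+\lambda\theta_0\big||x|-|y|\big|\big)^2|K(x,y)|^2dx\lessapprox\lambda\theta_0\max\{1,T^{-1}\}.
\end{equation}
Consequently $\|1_US1_U\|_{4\to4}\lessapprox1$ for every set $U\subset\D$ of diameter $O(\Gamma T)$.
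\end{proposition}

\begin{proof}
By \eqref{confine} we may assume that $x$ and $y$ are within $O(\theta_0^2)$ of the boundary. We first prove \eqref{wp0} without the weight. Proposition~\ref{bessel} gives $J_\nu(z)^2\lesssim z^{-1/2}(1+|z-|\nu||)^{-1/2}$. For $z\sim\lambda$ the sum of these bounds over any $O(\lambda\theta_0^2)$ values of $\nu$ is $O(\theta_0)$. So for $S^0_{F\Pi_0}$ Plancherel's theorem gives $\|K(\cdot,y)\|_2^2\lesssim\lambda\theta_0\|F\|_2^2$, as required.

For $S_{F\Pi_0}$ we have
$$
\|K(\cdot,y)\|_2^2=\sum_{\nu,k}|F\Pi_0|^2(j_{\nu,k},\nu)\,|e_{\nu,k}(y)|^2 .
$$
The functions $r^{1/2}J_\nu(j_{\nu,k}r)$ are the Dirichlet eigenfunctions on $(0,1)$ of
$$
P_\nu=-\partial_r^2+(\nu^2-\tfrac14)(r^{-2}-1).
$$
The potential is non-negative, and the eigenvalues $j_{\nu,k}^2-\nu^2+\frac14$ which occur are $O(\lambda^2\theta_0^2)$. Every unit vector $v$ in the span of these eigenfunctions therefore satisfies $\|v\|_\infty^2\le2\|v'\|_2\lesssim\lambda\theta_0$. Hence, for each $\nu$, the sum of $|e_{\nu,k}(y)|^2$ over the relevant $k$ is $O(\lambda\theta_0)$.

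To sum in $\nu$ we use $\sup_I|F|^2\le|I|^{-1}\int_I|F|^2+2\int_I|FF'|$ for intervals $I$. If $T\le\lambda^{-1/3}$, then $\lambda\theta_0^2=\Gamma^2/T$, and this gives
$$
\sum_\nu\ \sup_{|\tau-|\nu||\le2\lambda\theta_0^2}|F(\tau)|^2\lesssim\Gamma^2\|F\|_2^2 .
$$
If $T>\lambda^{-1/3}$, then by Proposition~\ref{bessel}(iii) only $k\lesssim\Gamma^3$ occur, and for each $k$ the numbers $j_{\nu,k}$, $\nu\ge1$, are uniformly separated. Thus $\sum_\nu|F(j_{\nu,k})|^2\lesssim(1+T)\|F\|_2^2$. The unweighted estimate follows in both cases.

To insert the weight it suffices to show that $K(x,y)$ is negligible when $||x|-|y||\ge C\Gamma^3/(\lambda\theta_0)$. For $T>\lambda^{-1/3}$ this is \eqref{confine}. Let $T\le\lambda^{-1/3}$. After conjugation by $r^{1/2}$, the operator $S$ acts on the $\nu$-th Fourier mode as $G(H)$, where $H=(\lambda\theta_0)^{-2}P_\nu$ is taken on $(0,1)$ or on $(0,\infty)$. The function $G$ is supported in a fixed interval and $\|G\|_{C^l}\lesssim\Gamma^{2l}$.

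In the variable $\lambda\theta_0r$ we have $H=-\partial^2+V$, with $V\ge0$ where $r\le1$. Take an interval of length $\Gamma^3$ in that region, and let $1_-$ and $1_+$ be the indicators of the two sides of it. Let $z\notin\R$ be bounded and $u=(H-z)^{-1}1_-f$. Choose nested cutoffs $\beta_1,\beta_2,\dots$ which pass from $0$ to $1$ inside the interval, at scale $\Gamma^3$. Then $(H-z)\beta_{l+1}u=-2\beta_{l+1}'u'-\beta_{l+1}''u$. Since $V\ge0$ on the interval, Caccioppoli's inequality bounds the norm of the right side by $C\Gamma^{-3}\|\beta_lu\|_2$. By iteration,
$$
\|1_+(H-z)^{-1}1_-\|_{2\to2}\lesssim\Gamma^{-3l}|\operatorname{Im}z|^{-l-1}.
$$
The Helffer-Sj\"ostrand formula \cite[Section 2.2]{Da} now gives $\|1_+G(H)1_-\|\lesssim\Gamma^{-3l}\|G\|_{C^{l+2}}\lesssim\Gamma^{4-l}$. The first derivatives of the kernel of $G(H)$ are bounded by a power of $\lambda$, so this kernel is also pointwise negligible in the stated region. Summation over $\nu$ proves \eqref{wp0}.

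The reciprocal of the weight in \eqref{wp0} has integral $O(\min\{1,\Gamma T\}/(\lambda\theta_0))$ over $U$. Hence $\int_U|K(x,y)|dx\lessapprox1$ by the Cauchy-Schwarz inequality. The same holds for the adjoint, and Schur's test completes the proof.
\end{proof}

Now let $\theta_0\le\theta\le1$. A \emph{layer function} of angle $\theta$ is a smooth function $\Pi(\tau,\nu)$ on $\R^2$ with $|\partial^\alpha\Pi|\lesssim(\lambda\theta^2)^{-|\alpha|}$, supported in a convex region
\begin{equation}\label{layer}
\tau\sim\lambda,\qquad\tau+\nu\sim\lambda,\qquad\tau-\nu\sim\lambda\theta^2 .
\end{equation}
In this region define $\sigma(\tau,\nu)$ by $\partial_\nu\omega=-\arccos\sigma$. It is a corrected version of $\nu/\tau$, which remains accurate after any number of reflections. Since $\lambda\theta^3\ge\Gamma^3$, Proposition~\ref{bessel} shows that in \eqref{layer}
\begin{gather}
\partial_\tau\omega\sim\theta,\qquad|\partial^\alpha\nabla\omega|\lesssim\theta(\lambda\theta^2)^{-|\alpha|},\label{omega}\\
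|\partial^\alpha(\sigma-\nu/\tau)|\lesssim(\lambda\theta)^{-1}(\lambda\theta^2)^{-|\alpha|},\qquad\partial_\nu\sigma\sim\lambda^{-1},\qquad1-\sigma^2\sim\theta^2,\label{sigma}\\
|\partial_\tau^lJ_\nu(\tau r)|\lesssim\theta^l\qquad(\nu\in\Z,\ 0\le r\le1).\label{dJ}
\end{gather}
For \eqref{dJ}, note that $\partial_\tau\Omega(\tau r,\nu)=(r^2-\nu^2/\tau^2)^{1/2}\lesssim\theta$, while every other differentiation in $\tau$ costs $O(\lambda^{-1/3})$.

Let $g(\tau,\nu)$ be supported in $\supp\Pi$, and let $\delta>0$ and $0<\rho\le1$. Divide the circle into equal arcs $I$ of length between $\rho$ and $2\rho$. For $q\in\Z$ put $\chi_q=\chi((\sigma/\delta-q)/3)$ and
$$
g_q(\tau,w)=\sum_\nu(\chi_qg)(\tau,\nu)e^{i\nu w},\qquad\mu(q,I)=\int\!\!\int_I|g_q(\tau,w)|^2dw\,\tau\,d\tau .
$$
One can think of $\mu(q,I)$ as the energy carried by the rays whose normal direction lies in $I$ and whose signed distance from the origin is $q\delta+O(\delta)$. We define
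\begin{equation}\label{defX}
X_{\delta,\rho}(g)=\rho^{-1}\sum_{q,I}\mu(q,I)^2 .
\end{equation}
For an interval $E$, we denote by $X^E_{\delta,\rho}(g)$ the part of this sum with $\dist(q\delta,E)\le C|E|$, where $C$ is a large constant.

The next lemma bounds $L^4$ norms by these sums. If $g$ is nearly invariant under $N$ reflections, then the lemma needs only arcs of length at least $\min\{1,N\delta/\theta\}$. These are the arcs which can be followed through $N$ reflections in Proposition~\ref{planch}.

\begin{lemma}\label{bilin}
Let $E$ be an interval of length $b\lesssim\theta^2$, and let $(\lambda b^2)^{-1}\lesssim\gamma\lesssim\lambda\theta^2$. Suppose that $a(t,\tau,\nu)$ vanishes unless $\nu/\tau\in E$, that $\Phi(t,\xi)$ is real, and that for $t\in[0,1]$, $\xi\in E$ and $l,l'\ge0$,
\begin{equation}\label{hypa}
|\partial_t^{l'}\partial_\nu^la|\lesssim(\lambda b)^{-l},\qquad|\partial_t^{l'}\partial_\xi^{l+2}\Phi|\lesssim\gamma b^{-l},\qquad|\partial_t\partial_\xi^2\Phi|\gtrsim\gamma .
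\end{equation}
Let $g$ be supported in $\supp\Pi$ and bounded by a power of $\lambda$. Let $N\ge0$. If $N>0$, assume also that $\gamma\gtrsim1/\theta$ and that $g$ is negligible unless $|B-1|\le\Gamma/N$. Put
$$
\gamma_*=\gamma+N/\theta,\qquad\delta_0=\max\{(\lambda\gamma_*)^{-1/2},\lambda^{-1}\},\qquad\rho(\delta)=\min\{1,\gamma_*\delta\}.
$$
Then $u(t,\tau,\phi)=\sum_\nu a(t,\tau,\nu)e^{i\tau\Phi(t,\nu/\tau)}g(\tau,\nu)e^{i\nu\phi}$ satisfies
$$
\int_0^1\!\!\int_0^{2\pi}\Big(\int|u|^2\tau\,d\tau\Big)^2d\phi\,dt\lessapprox\sum_\delta X^E_{\delta,\rho(\delta)}(g),
$$
where $\delta$ runs over the numbers $2^l\delta_0\lesssim b$, $l\ge0$. For these numbers $\lambda\delta\rho(\delta)\ge1$.
\end{lemma}

\begin{proof}
The last assertion is immediate, with equality for $\delta=\delta_0$. The hypotheses imply
\begin{equation}\label{sizes}
(\lambda\theta)^{-1}\lesssim(\lambda\gamma)^{-1/2}\lesssim b .
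\end{equation}
We may multiply $a$ by a layer function equal to $1$ on $\supp\Pi$. The quantity to be estimated is the integral of $\|u(\cdot,\tau,\cdot)u(\cdot,\tau',\cdot)\|_2^2$ against $\tau d\tau\,\tau'd\tau'$, and we compute this norm by Parseval's identity in $\phi$. Fix $\tau$, $\tau'$ and a frequency $\Sigma\in\Z$. For real $\nu$ write
$$
\xi=\nu/\tau,\quad\xi'=(\Sigma-\nu)/\tau',\quad\sigma=\sigma(\tau,\nu),\quad\sigma'=\sigma(\tau',\Sigma-\nu).
$$
By \eqref{sigma} and \eqref{sizes} only $|\sigma-\sigma'|\lesssim b$ occurs.

Put $\psi_{\delta_0}=\chi(\cdot/\delta_0)$, and $\psi_\delta=\chi(\cdot/\delta)-\chi(2\,\cdot/\delta)$ for $\delta>\delta_0$. Choose $\beta\in C_c^\infty((-1,1))$ with $\sum_q\beta(\cdot-q)=1$. The $\Sigma$-th Fourier coefficient of the product equals $\sum_{\delta,q}\sum_\nu c(\nu)e(t,\nu)$, where
\begin{align*}
c(\nu)&=(\chi_qg)(\tau,\nu)\,(\chi_qg)(\tau',\Sigma-\nu),\\
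e(t,\nu)&=\beta(\sigma/\delta-q)\,\psi_\delta(\sigma-\sigma')\,a(t,\tau,\nu)\,a(t,\tau',\Sigma-\nu)\,e^{i\Lambda(t,\nu)},
\end{align*}
and $\Lambda=\tau\Phi(t,\xi)+\tau'\Phi(t,\xi')$. Both $\sigma$ and $-\sigma'$ increase with $\nu$ at a rate comparable to $1/\lambda$. So for fixed $\delta$ the variable $\nu$ is restricted to an interval of length $O(\lambda\delta)$, and only $O(1)$ values of $q$ contribute. There are $O(\log\lambda)$ values of $\delta$. We can therefore estimate each term separately. Write $\rho=\rho(\delta)$.

\smallskip
\noindent{\it Step 1: localization.} If $\Gamma\rho>1$, put $\tilde c=c$. Otherwise let $\tilde c=c*k$, where $k$ is the sequence of Fourier coefficients of $\chi(w/(\Gamma\rho))$. In the second case $\rho=\gamma_*\delta\ge(\gamma/\lambda)^{1/2}$. By \eqref{sigma}, \eqref{hypa} and \eqref{sizes},
$$
|\partial_\nu\Lambda|\lesssim\gamma|\xi-\xi'|\lesssim\gamma\big(\delta+(\lambda\theta)^{-1}\big)\lesssim\rho,\qquad
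|\partial_\nu^{l+2}\Lambda|\lesssim\frac\gamma\lambda(\lambda b)^{-l}\lesssim\rho^{l+2}.
$$
Hence $|\partial_\nu^le|\lesssim\rho^l$, and $e-e*k$ is negligible by \eqref{series}. Since $k$ is even, we may replace $\sum_\nu c\,e$ by $\sum_\nu\tilde c\,e$. We also have $g_q(\tau,w)g_q(\tau',w')=\sum_\Sigma e^{i\Sigma w'}\sum_\nu c(\nu)e^{i\nu(w-w')}$. So in both cases
\begin{equation}\label{pars}
\sum_\Sigma\sum_\nu|\tilde c(\nu)|^2\lesssim\iint_{|w-w'|\le4\Gamma\rho}|g_q(\tau,w)|^2|g_q(\tau',w')|^2dw\,dw',
\end{equation}
with distances measured on the circle.

\smallskip
\noindent{\it Step 2: almost orthogonality.} We claim that
\begin{equation}\label{claim}
\int_0^1\Big|\sum_\nu\tilde c(\nu)e(t,\nu)\Big|^2dt\lessapprox\rho^{-1}\sum_\nu|\tilde c(\nu)|^2 .
\end{equation}
For $\delta=\delta_0$ this follows from the Cauchy-Schwarz inequality, as there are $O(\lambda\delta_0)=O(1/\rho)$ terms. Let $\delta>\delta_0$. Splitting the sum according to the sign of $\sigma-\sigma'$, we may assume that $\nu$ ranges over an interval on which $|\sigma-\sigma'|\sim\delta$ and $\xi,\xi'\in E$. On this interval
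\begin{equation}\label{gram}
\Big|\int_0^1e(t,\nu)\overline{e(t,\tilde\nu)}\,dt\Big|\lesssim\frac1{1+\gamma\delta|\nu-\tilde\nu|}.
\end{equation}
Indeed, this is trivial if $\lambda\gamma\delta^2\lesssim1$. Otherwise $\delta$ is much larger than $(\lambda\theta)^{-1}$ by \eqref{sizes}, so $|\xi-\xi'|\sim\delta$. Then $\partial_t\partial_\nu\Lambda=\int_{\xi'}^\xi\partial_t\partial_\xi^2\Phi$ has constant sign and size $\gamma\delta$, and $|\partial_t^2\partial_\nu\Lambda|\lesssim\gamma\delta$. One integration by parts in $t$ gives \eqref{gram}. By Schur's test, \eqref{claim} holds with $1+(\gamma\delta)^{-1}$ in place of $\rho^{-1}$. This settles the case $N=0$.

Let $N>0$ and put $\Psi(\nu)=2\omega(\tau,\nu)+2\omega(\tau',\Sigma-\nu)$. Then
$$
|\Psi'(\nu)|=2|\arccos\sigma-\arccos\sigma'|\sim|\sigma-\sigma'|/\theta .
$$
By assumption $c(\nu)$ is negligible unless $\dist(\Psi(\nu),2\pi\Z)\lesssim\Gamma/N$. The same is true of $\tilde c(\nu)$ on the support of $e$. To see this when $\Gamma\rho\le1$, note that $k(\nu)$ is negligible for $|\nu|\ge1/\rho$, and that over a distance $1/\rho$ the function $\Psi$ changes by $O(\delta/(\theta\rho))=O(1/N)$.

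On our interval $\Psi$ is monotone and $|\Psi'|\sim\delta/\theta$. Hence each subinterval of length $\theta/\delta$ contains $\lessapprox1+\theta/(N\delta)$ integers at which $\tilde c$ is not negligible. Since $\gamma\theta\gtrsim1$, the bound \eqref{gram} is $O(1/(1+l))$ for two such subintervals which are $l$ steps apart. Schur's test gives \eqref{claim} with $1+\theta/(N\delta)$ in place of $\rho^{-1}$. The smaller of the two bounds is $O(1/\rho)$, so \eqref{claim} is proved.

\smallskip
Finally we sum \eqref{claim} over $\Sigma$, use \eqref{pars} and integrate in $\tau$ and $\tau'$. Each arc $I$ is within $4\Gamma\rho$ of $O(\Gamma)$ other arcs, so the result is $\lessapprox\rho^{-1}\sum_I\mu(q,I)^2$. Summation over $q$ and $\delta$ proves the lemma.
\end{proof}

For $1/2\le N\le\lambda^{A+1}$ put
$$
D_N=\sum_n\chi(n/N)B^n .
$$
Then $D_{1/2}=1$, and by Poisson's formula $D_N$ is negligible unless $|B-1|\le\Gamma/N$. The following proposition is our phase space version of the weighted Plancherel estimate. The factor $\rho\theta^2$ in it is the area of the region in which the energy $\mu(q,I)$ can originate.

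\begin{proposition}\label{planch}
Let $\Pi$ be a layer function of angle $\theta$ and let $g=D_N\Pi\,\cH f$. Suppose that $\delta\lesssim\theta^2$, $\lambda\delta\rho\ge1$ and $\min\{1,N\delta/\theta\}\le\rho\le1$. Then
\begin{equation}\label{wp}
\sum_{q,I}\mu(q,I)\lessapprox N\|f\|_2^2,\qquad\sup_{q,I}\mu(q,I)\lessapprox N\rho\,\theta^2\|f\|_\infty^2 .
\end{equation}
Consequently $X_{\delta,\rho}(g)\lessapprox N^2\theta^2\|f\|_4^4$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{wp} by interpolation, applied to the linear map $f\mapsto(1_Ig_q)_{q,I}$ from $L^p(\D)$ to $\ell^p(L^2(\tau d\tau\,dw))$ with $p=2$ and $p=\infty$.

By \eqref{omega} and \eqref{dJ}, the integral $\int B^n|\Pi\cH f|^2\tau d\tau$ satisfies \eqref{ibp} with $Q=\theta$ and $R=|n|$. It is thus negligible for $|n|\ge\Gamma$. Together with \eqref{hankel} this shows that, for every set $\mathcal G$ of integers,
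\begin{equation}\label{group}
\sum_\nu\int\Big|\sum_{n\in\mathcal G}\chi(n/N)B^n\,\Pi\,\cH f\Big|^2\tau\,d\tau\lessapprox\#\mathcal G\,\|f\|_2^2 .
\end{equation}
This gives the first estimate in \eqref{wp}. By \eqref{confine} we may replace $f$ by its restriction to an annulus of area $O(\theta^2)$, so we also get the second estimate when $\rho=1$. From now on $\rho<1$, and therefore
\begin{equation}\label{rho}
\rho\ge N\delta/\theta,\qquad\rho\ge(\lambda\delta)^{-1},\qquad\rho^2\ge N/(\lambda\theta).
\end{equation}
Fix $q$ and $I$. Divide the integers $|n|\le2N$ into groups $\mathcal G$ of $\lceil\rho/\theta\rceil$ consecutive elements, the last group possibly shorter, and write $g_q=\sum_{\mathcal G}g_q^{\mathcal G}$ accordingly. Choose a trigonometric polynomial $v\ge1_I$ of degree at most $1/\rho$ such that $v(w)\lesssim(1+\dist(w,I)/\rho)^{-l}$ for all $l$.

\smallskip
\noindent{\it Step 1: distant groups are orthogonal.} Consider the inner product in $L^2(v\,dw\,\tau d\tau)$ of the terms of $g_q$ with indices $n$ and $n'$. It is a sum, over $|\nu-\nu'|\le1/\rho$, of integrals in $\tau$ with phase $2n\omega(\tau,\nu)-2n'\omega(\tau,\nu')$. By \eqref{omega} the derivative of this phase is
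$$
2(n-n')\partial_\tau\omega(\tau,\nu)+O\big(N/(\lambda\theta\rho)\big),
$$
and the error is $O(\rho)$ by \eqref{rho}. Each further derivative of the phase gains a factor $(\lambda\theta^2)^{-1}\le\theta$. Each derivative of the amplitude costs $O(\theta+(\lambda\delta)^{-1})$. Hence \eqref{ibp} applies with $Q=\theta+\rho$ and $R=\Gamma$ as soon as $|n-n'|\theta\ge\Gamma(\theta+\rho)$. It follows that
\begin{equation}\label{orth}
\mu(q,I)\lessapprox\sum_{\mathcal G}\iint v\,|g_q^{\mathcal G}|^2dw\,\tau\,d\tau .
\end{equation}

\smallskip
\noindent{\it Step 2: each group sees a small part of the disc.} Fix a value $\xi_0$ taken by $\sigma$ on $\supp(\chi_q\Pi)$, and put $w_0=2\arccos\xi_0=O(\theta)$. For fixed $\tau$ and $n$ let $m(\nu)=(\chi_q\Pi B^n)(\tau,\nu)$. The corresponding term of $g_q(\tau,w)$ is a bounded multiple of
\begin{equation}\label{kern}
\int_\D f(x)\int_0^{2\pi}e^{i\tau r\sin(u-\phi)}\check m(w-u)\,du\,dx ,
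\end{equation}
where $(r,\phi)$ are the polar coordinates of $x$. On the support of $m$ we have $|2n\partial_\nu\omega+nw_0|\lesssim N\delta/\theta$. By \eqref{omega} and \eqref{rho}, the $l$-th derivative of $m(\nu)e^{inw_0\nu}$ is therefore $O(\rho^l)$. By \eqref{series} we may insert in \eqref{kern} a smooth cutoff to $|w-u-nw_0|\le2\Gamma\rho$. Only $\dist(w,I)\le\Gamma\rho$ matters in \eqref{orth}, and $nw_0$ varies by $O(\rho)$ within a group. So $u$ is restricted to an arc $I_{\mathcal G}$ of length $O(\Gamma\rho)$, which does not depend on $\tau$, $w$ or $n\in\mathcal G$.

Put $\rho_1=\min\{\rho,\theta\}$, $d(x,u)=|r\cos(u-\phi)-\xi_0|$ and
$$
U_{\mathcal G}=\{x\in\D\colon d(x,u)\le\Gamma\theta\rho_1\text{ for some }u\in I_{\mathcal G}\}.
$$
Since $1-\xi_0^2\sim\theta^2$, for $x\in\D$ we have
\begin{equation}\label{chord}
|r\sin(u-\phi)|\lesssim\theta+d(x,u)^{1/2}.
$$
Hence the part of $U_{\mathcal G}$ which comes from a subarc of length $\rho_1$ lies in a rectangle with sides $\lessapprox\theta$ and $\lessapprox\theta\rho_1$. This shows that $|U_{\mathcal G}|\lessapprox\rho\theta^2$.

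We claim that the inner integral in \eqref{kern} is negligible for $x\notin U_{\mathcal G}$. Put $Q=\lambda\theta\rho_1$. By \eqref{rho} and the bounds $\lambda\theta^3\ge1$ and $\delta\lesssim\theta^2$, we have $Q\gtrsim\rho_1^{-1}\ge\theta^{-1}$ and $Q\gtrsim\lambda\delta$. By \eqref{sigma}, $m$ is supported within $O(Q)$ of the integer $\nu_0$ nearest to $\tau\xi_0$. Factor $e^{-i\nu_0u}$ out of $\check m(w-u)$. Each derivative of the remaining amplitude costs $O(Q)$. The phase $\Phi(u)=\tau r\sin(u-\phi)-\nu_0u$ satisfies $|\Phi'|\sim\lambda d(x,u)\ge\Gamma Q$. Since $d(x,u)\ge\theta\rho_1\ge\rho_1^2$, \eqref{chord} gives $|\Phi''|\lesssim|\Phi'|/\rho_1$, and all higher derivatives are $O(\lambda)=O(|\Phi'|/\rho_1^2)$. So \eqref{ibp} proves the claim.

We may thus replace $f$ by $1_{U_{\mathcal G}}f$ in the term of \eqref{orth} with index $\mathcal G$. By \eqref{group} this term is $\lessapprox\#\mathcal G\,\rho\theta^2\|f\|_\infty^2$. Summation over the groups proves \eqref{wp}.
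\end{proof}

We can now estimate the contribution of a layer. A chord of angle $\theta$ has length comparable to $\theta$, so we distinguish between layers in which there is time for many reflections and layers in which there is time for at most one.

\begin{proposition}\label{layers}
If $\Pi$ is a layer function of angle $\theta\in[\theta_0,1]$, then
$$
\|S_{F\Pi}-S^0_{F\Pi}\|_{4\to4}\lessapprox1 .
$$
\end{proposition}

\begin{proof}
We first cut $J_\nu(\tau r)$ into pieces to which Lemma~\ref{bilin} applies. Write $\xi=\nu/\tau$ and $\bar r=r+1/\lambda$. The function
$$
b(r,\xi)=\max\{r-|\xi|,\ \lambda^{-2/3}\bar r^{1/3}\}\le\bar r
$$
is uniformly Lipschitz. So $[0,1]\times\R$ has a smooth partition of unity of Whitney type, adapted to boundedly overlapping squares which we call tiles. Each tile has a dyadic side $b$, and on it $b(r,\xi)\sim b$ and $\bar r\sim r_0$ for some dyadic $r_0$. By Proposition~\ref{bessel}(ii) we may discard the tiles on which $|\xi|\ge r+\Gamma b$. We also discard those which do not meet the layer. Each line $r=\mathrm{const}$ meets $\lessapprox1$ of the remaining tiles.

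Consider a tile $[r_1,r_1+b]\times E$. Put $r=r_1+bt$ and $\gamma=(r_0b)^{-1/2}$. The corresponding piece of $J_\nu(\tau r)$ is a sum of at most two terms
\begin{equation}\label{tile}
(\lambda^2r_0b)^{-1/4}\,a(t,\tau,\nu)\,e^{i\tau\Phi(t,\nu/\tau)}
\end{equation}
which satisfy \eqref{hypa}. Indeed, if $b$ is much larger than $\lambda^{-2/3}r_0^{1/3}$, we use Proposition~\ref{bessel}(i) and take $\Phi=\pm\Omega(r,\xi)$. Otherwise $\lambda\gamma b^2\sim1$, and Proposition~\ref{bessel}(ii) gives a non-oscillating amplitude, up to a factor $e^{i\pi\nu}$ for negative $\nu$. To meet the last condition in \eqref{hypa} we then add $\gamma t(\xi-\xi_1)^2$ to the phase, where $\xi_1\in E$, and compensate for it in the amplitude.

We have $b\lesssim\theta^2$, so $\gamma\gtrsim1/\theta$, and also $\lambda\gamma b^2\gtrsim1$. If $\theta$ is small, then $r_0\sim1$ and $\gamma\lesssim\lambda^{1/3}$, while $\gamma\lesssim\lambda$ in all cases. Hence $\gamma\lesssim\lambda\theta^2$, as Lemma~\ref{bilin} requires.

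\smallskip
\noindent{\it Part 1: $\theta\le\Gamma^2T$.} Let $1/2\le N\le\lambda^{A+1}$ and $g=D_N\Pi\cH f$. The Cauchy-Schwarz inequality and \eqref{hypF} give
\begin{equation}\label{CS}
|S^0_{F\Pi D_N}f|^2\lesssim\frac\lambda T\int\Big|\sum_\nu J_\nu(\tau r)g(\tau,\nu)e^{i\nu\phi}\Big|^2\tau\,d\tau .
\end{equation}
Insert \eqref{tile}, square and integrate over $\D$. On a tile $r\,dr\lesssim r_0b\,dt$, so Lemma~\ref{bilin} yields
$$
\|S^0_{F\Pi D_N}f\|_4^4\lessapprox T^{-2}\sum_{\text{tiles}}\ \sum_\delta X^E_{\delta,\rho(\delta)}(g).
$$
There are $O(\log^2\lambda)$ pairs $(r_0,b)$. Tiles with the same pair lead to the same values of $\delta$ and $\rho(\delta)$. They lie in $|r-|\xi||\lesssim\Gamma b$, so each $q$ is counted for only $O(\Gamma)$ of them. By Proposition~\ref{planch},
\begin{equation}\label{many}
\|S^0_{F\Pi D_N}\|_{4\to4}\lessapprox(N\theta/T)^{1/2}.
\end{equation}
With $N=1/2$ this bounds $S^0_{F\Pi}$. Next take $N=\Gamma(1+T/\theta)$. The kernel of $S^0_{F\Pi B^n}$ is built from the integrals
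\begin{equation}\label{nth}
\int F(\tau)\Pi(\tau,\nu)B(\tau,\nu)^nJ_\nu(\tau r)J_\nu(\tau r')\,\tau\,d\tau .
\end{equation}
For $|n|\ge N$ they satisfy \eqref{ibp} with $Q=T+\theta$ and $R=\Gamma|n|/N$, by \eqref{omega} and \eqref{dJ}. So Proposition~\ref{poisson} shows that $S_{F\Pi}-S^0_{F\Pi D_N}$ has a negligible kernel, and \eqref{many} bounds $S_{F\Pi}$ as well.

\smallskip
\noindent{\it Part 2: $\theta>\Gamma^2T$.} By Proposition~\ref{poisson} we must consider \eqref{nth} for $n\ne0$. Fix a small $c>0$ such that $r-|\xi|\sim\theta^2$ in the layer whenever $1-c\theta^2\le r\le1$.

Suppose that $|n|\ge2$ or $\min\{r,r'\}\le1-c\theta^2$. Decompose both Bessel functions into tiles and use Proposition~\ref{bessel}. The derivatives in $\tau$ of the resulting phases are
$$
2n\partial_\tau\omega\pm\sqrt{r^2-\xi^2}\pm\sqrt{r'^2-\xi^2},
$$
where a square root is absent for a non-oscillating tile. They have size $|n|\theta$, because $\partial_\tau\omega=\sqrt{1-\xi^2}+O(\theta\Gamma^{-3})$. Thus \eqref{ibp} applies with $Q=T+\lambda^{-1/3}\lesssim\theta/\Gamma$ and $R=\Gamma|n|$, and these terms have a negligible sum.

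It remains to treat $n=\pm1$ and $r,r'\ge1-c\theta^2$. The two signs are handled in the same way, so let $n=-1$. Write $J_\nu=\frac12M(e^{i\omega}+e^{-i\omega})$ in both factors. Three of the four terms are negligible as above. The fourth is a constant multiple of
\begin{gather*}
\int F(\tau)\Pi(\tau,\nu)V(r,\tau,\nu)V(r',\tau,\nu)\,\tau\,d\tau,\\
V(r,\tau,\nu)=M(\tau r,\nu)e^{i(\omega(\tau r,\nu)-\omega(\tau,\nu))}.
\end{gather*}
By Proposition~\ref{bessel}(i),
\begin{equation}\label{V}
V=(\lambda\theta)^{-1/2}a\,e^{i\tau\Phi},\qquad\Phi=\Omega(r,\xi)-\Omega(1,\xi),
\end{equation}
where $a$ is bounded, each derivative of $a$ in $\tau$ or $\nu$ costs $(\lambda\theta^2)^{-1}\le T$, and each derivative in $r$ costs $\theta^{-2}$. The derivative in $\tau$ of the total phase has size $(2-r-r')/\theta$. By \eqref{ibp} with $Q=T$, we may restrict both $r$ and $r'$ to $[1-h,1]$, where $h=\Gamma T\theta\le\theta^2/\Gamma$. We are left with the operator
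\begin{gather*}
Sf=1_{[1-h,1]}(r)\int F(\tau)\sum_\nu V(r,\tau,\nu)g(\tau,\nu)e^{i\nu\phi}\,\tau\,d\tau,\\
g(\tau,\nu)=\Pi(\tau,\nu)\int_{1-h}^1V(r,\tau,\nu)f_\nu(r)\,r\,dr .
\end{gather*}
With $r=1-ht$, the representation \eqref{V} satisfies the hypotheses of Lemma~\ref{bilin} for $b\sim\theta^2$, $\gamma=h\theta^{-3}$ and $N=0$. Here we use $\lambda h\theta\ge1$ and $\gamma\le1/\theta\le\lambda\theta^2$. Arguing as in \eqref{CS}, we obtain
\begin{equation}\label{one}
\|Sf\|_4^4\lessapprox\frac h{T^2\theta^2}\sum_\delta X_{\delta,\rho(\delta)}(g).
\end{equation}

For this $g$ the analogue of \eqref{wp} is easy. Integration by parts gives
$$
\Big|\int|\Pi|^2V(r,\tau,\nu)\overline{V(r',\tau,\nu)}\,\tau\,d\tau\Big|\lesssim\lambda\theta\,(1+\lambda\theta|r-r'|)^{-2}.
$$
Hence $\sum_{q,I}\mu(q,I)\lesssim\|f\|_2^2$ by Schur's test. Now fix $q$, and a value $\xi_0$ taken by $\nu/\tau$ on $\supp(\chi_q\Pi)$. Suppose that $\rho=\rho(\delta)<1$. The computation in Step~1 of Lemma~\ref{bilin} shows that the $l$-th derivative in $\nu$ of $\chi_q\Pi Ve^{-i\nu\partial_\xi\Phi(t,\xi_0)}$ is $O(\rho^l)$. By \eqref{series}, up to a negligible error $\mu(q,I)$ depends only on the values of $f$ on the set
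$$
1-h\le r\le1,\qquad\dist\big(\phi-\partial_\xi\Phi(t,\xi_0),I\big)\le\Gamma\rho .
$$
This set has area $O(\Gamma\rho h)$, so $\mu(q,I)\lessapprox\rho h\|f\|_\infty^2$. The same bound is obvious if $\rho=1$. Interpolation gives $X_{\delta,\rho}(g)\lessapprox h\|f\|_4^4$. Since $h=\Gamma T\theta$, \eqref{one} shows that $\|S\|_{4\to4}\lessapprox1$.
\end{proof}

Adding up the layers, we reach the result of this section.

\begin{proposition}\label{main}
Let $\zeta\in C_c^\infty(\R_+)$, $A\ge1$ and $\varepsilon'>0$. If $\lambda$ is large, $\lambda^{-11/12}\le T\le\lambda^A$ and $\supp\hat F\subset[-T,T]$, then
$$
\|\zeta(\sqrt L/\lambda)F(\sqrt L)\|_{4\to4}\le C\lambda^{\varepsilon'}T^{1/2}\|F\|_2,
$$
where $C$ is independent of $\lambda$, $T$ and $F$.
\end{proposition}

\begin{proof}
Normalize $F$ as in \eqref{hypF} and put $m(\tau)=\zeta(\tau/\lambda)F(\tau)$. The function $\hat m$ is negligible and rapidly decreasing outside $[-2T,2T]$. By finite propagation speed, applied to $m(\tau)+m(-\tau)$, the kernel of $S_m$ is negligible for $|x-y|\ge\Gamma T$. By a covering argument it suffices to estimate $1_US_m1_U$ for sets $U$ of diameter $O(\Gamma T)$.

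Decompose $\zeta(\tau/\lambda)$ dyadically in $\tau-|\nu|$. We obtain $\Pi_0$, a term supported in $|\nu|\ge\tau+\lambda\theta_0^2$, and $O(\log\lambda)$ terms $\Pi$. Each of the latter is a layer function, possibly after the symmetry $\phi\mapsto-\phi$. The second term does not contribute to $S_m$, and its contribution to $S_m^0$ is negligible by Proposition~\ref{bessel}(ii). Thus, up to a negligible error,
$$
S_m=S_m^0+\big(S_{F\Pi_0}-S^0_{F\Pi_0}\big)+\sum_\Pi\big(S_{F\Pi}-S^0_{F\Pi}\big).
$$
By Proposition~\ref{known}(i), $\|S^0_m\|_{4\to4}\lesssim(\lambda T)^{s-1/2}$ for every $s>1/2$, so this norm is $\lessapprox1$. Propositions~\ref{glance} and \ref{layers} control the other terms. It remains to choose $\varepsilon$ small.
\end{proof}

\section{The multiplier theorems}\label{sec4}

To deduce Theorems~\ref{thm1} and \ref{thm2} from Proposition~\ref{main} we have to remove the factor $\lambda^{\varepsilon'}$. It matters only for very smooth multipliers, and for those we can compare the disc with flat models.

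\begin{lemma}\label{flat}
Let $s>1/2$ and let $F$ be supported in a fixed compact subset of $\R_+$. Then for large $\lambda$,
$$
\|F(\sqrt L/\lambda)\|_{4\to4}\lesssim\|F\|_{W_2^s}+\lambda^{-1/4}\|F\|_{C^3}.
$$
\end{lemma}

\begin{proof}
Let $L_0=-\Delta$ on $\R^2$. Let $L_1=-\partial_r^2-\partial_\phi^2$ on the half-cylinder $(-\infty,1)\times\R/2\pi\Z$, with the Dirichlet condition. Both $F(\sqrt{L_0}/\lambda)$ and $F(\sqrt{L_1}/\lambda)$ have norm $O(\|F\|_{W_2^s})$ on $L^4$ and $O(\|F\|_{C^3})$ on $L^\infty$. For $L_0$ the first bound is Proposition~\ref{known}(i) and the second is elementary. They pass to $L_1$ by de Leeuw's restriction theorem \cite{dL} and odd reflection.

Put $\beta(r)=\chi(\lambda^{1/2}(1-r))$. Multiplication by $1-\beta$ defines a map $\iota_0$ from functions on the plane to functions on $\D$. Multiplication by $\beta$ defines a similar map $\iota_1$ on the half-cylinder. These maps respect the domains of the operators. For $l=0,1$, the operator $L\iota_l-\iota_lL_l$ has coefficients $O(\lambda^{-1/2})$, $O(\lambda^{1/2})$ and $O(\lambda)$ in orders two, one and zero. Hence $R=\lambda^2(L+\lambda^2)^{-1}$ and $R_l=\lambda^2(L_l+\lambda^2)^{-1}$ satisfy $\|R\iota_l-\iota_lR_l\|_{2\to2}\lesssim\lambda^{-1/2}$. Duhamel's formula gives
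$$
\|e^{itR}\iota_l-\iota_le^{itR_l}\|_{2\to2}\lesssim|t|\lambda^{-1/2}.
$$
Write $F(\sqrt L/\lambda)$ as a function of $R$ and use Fourier inversion. This shows that $F(\sqrt L/\lambda)\iota_l-\iota_lF(\sqrt{L_l}/\lambda)$ has norm $O(\lambda^{-1/2}\|F\|_{C^3})$ on $L^2$. By Proposition~\ref{known}(ii) it has norm $O(\|F\|_{C^3})$ on $L^\infty$. So its norm on $L^4$ is $O(\lambda^{-1/4}\|F\|_{C^3})$. The lemma follows, since $f=\iota_0f+\iota_1(1_{\{r>1/2\}}f)$ for $f\in L^4(\D)$.
\end{proof}

\begin{proposition}\label{single}
Let $1<p<\infty$ and $s>s(p)$. For all $F$ supported in a fixed compact subset of $\R_+$,
$$
\sup_{\lambda>0}\|F(\sqrt L/\lambda)\|_{p\to p}\lesssim\|F\|_{W_2^s}.
$$
\end{proposition}

\begin{proof}
First let $p=4$ and $\|F\|_{W_2^s}=1$. For bounded $\lambda$ only finitely many eigenvalues are involved, so assume that $\lambda$ is large. Choose $\zeta\in C_c^\infty(\R_+)$ equal to $1$ on the given compact set. A Littlewood-Paley decomposition gives
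$$
F=\zeta F_0+\sum_R\zeta F_R ,
$$
where $R=2^l\lambda^{1/12}$ with $l\ge1$, $\supp\hat F_0\subset[-2\lambda^{1/12},2\lambda^{1/12}]$, $\|F_0\|_{W_2^s}\le1$, $\supp\hat F_R\subset[-2R,2R]$ and $\|F_R\|_2\lesssim R^{-s}$.

Bernstein's inequality gives $\|\zeta F_0\|_{C^3}\lesssim\lambda^{1/4}$, so Lemma~\ref{flat} bounds the first term uniformly. For $R\le\lambda^A$ we apply Proposition~\ref{main} to $F_R(\cdot/\lambda)$ with $T=2R/\lambda$, and get
$$
\|(\zeta F_R)(\sqrt L/\lambda)\|_{4\to4}\lesssim\lambda^{\varepsilon'}R^{1/2-s}.
$$
For $R>\lambda^A$ the $L^2\to L^\infty$ estimate in Proposition~\ref{known}(ii) bounds this norm by $C\lambda\|F_R\|_\infty\lesssim\lambda R^{1/2-s}$. Choose $\varepsilon'\le(s-1/2)/12$ and $A\ge(s-1/2)^{-1}$. Then the sum over $R$ is bounded uniformly in $\lambda$.

Duality and interpolation give the range $4/3\le p\le4$. For $1<p<4/3$ we apply complex interpolation to the bilinear map $(F,f)\mapsto(\zeta F)(\sqrt L/\lambda)f$. One endpoint is $p=4/3$. The other is Proposition~\ref{known}(iii), with an exponent close to $1$. The range $p>4$ follows by duality.
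\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm1} and \ref{thm2}]
Given $p$ and $s>s(p)$, choose $p_0$ with $1<p_0<\min\{p,p'\}$ and $s>s(p_0)$. Proposition~\ref{single} for the exponent $p_0$, together with Proposition~\ref{known}(iv), proves Theorem~\ref{thm1}.

For Theorem~\ref{thm2} write $(1-\tau^2)_+^\kappa=G(\tau^2)+F(\tau)$ for $\tau\ge0$, where $G\in C_c^\infty(\R)$ and $F$ is supported in $[1/2,1]$. Then $F\in W_2^s$ for all $s<\kappa+1/2$. If $1<p<\infty$, sufficiency follows from Propositions~\ref{known}(ii) and \ref{single}. For $p=1$ and $p=\infty$ it is contained in Proposition~\ref{known}(iii). Necessity is Proposition~\ref{sharp} below.
\end{proof}

\section{Final remarks}\label{sec5}

Our proof depends on two special features of the disc: the billiard flow is completely integrable, and its rotation angle $2\arccos\sigma$ is strictly monotone in $\sigma$. It would be interesting to find the critical exponent for other strictly convex domains, for example for ellipses. Balls of higher dimension are another natural problem. The argument above does not cover either case.

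We end by checking that the exponents in Theorems~\ref{thm1} and \ref{thm2} are optimal. This is an instance of the transplantation principle of \cite{KST}.

\begin{proposition}\label{sharp}
Let $p\ne2$ and $\kappa\ge0$. If the operators $(1-tL)_+^\kappa$ are uniformly bounded on $L^p(\D)$, then $\kappa>s(p)-1/2$. Consequently Theorem~\ref{thm1} fails for every $s<s(p)$.
\end{proposition}

\begin{proof}
Let $L_R$ be the Dirichlet Laplacian on the disc of radius $R$. By scaling, the operators $(1-L_R)_+^\kappa$ are uniformly bounded on $L^p$. Let $f,g\in C_c^\infty(\R^2)$. For fixed $t$ and large $R$, finite propagation speed gives $\cos(t\sqrt{L_R})f=\cos(t\sqrt{-\Delta})f$. So the spectral measure of $L_R$ at $f$ converges weakly to that of $-\Delta$, which has no atoms. By polarization,
$$
\langle(1-L_R)_+^\kappa f,g\rangle\longrightarrow\langle(1+\Delta)_+^\kappa f,g\rangle .
$$
Hence $(1+\Delta)_+^\kappa$ is bounded on $L^p(\R^2)$. The theorems of Herz \cite{Her} and Fefferman \cite{Fe1} now give $\kappa>s(p)-1/2$. For the last assertion, note that the multiplier $u\mapsto(1-u)_+^{s(p)-1/2}$ satisfies the hypothesis of Theorem~\ref{thm1} for every $s<s(p)$.
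\end{proof}

\end{document}
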